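\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
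\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\oS}{\overline{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[A volume bound for Teichm\"uller curves]{A volume bound for Teichm\"uller curves in non-arithmetic orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the total Euler characteristic of the Teichm\"uller curves in a non-arithmetic rank 1 orbit closure of translation surfaces by an explicit constant times the volume of the orbit closure. The constant depends only on the dimension. A similar bound holds in every rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and results}
Since Veech's work on triangular billiards \cite{V}, a basic problem about translation surfaces has been to locate those whose $GL^+(2,\bR)$ orbit is closed. Lanneau, Nguyen and Wright proved that a non-arithmetic rank 1 orbit closure contains only finitely many closed orbits \cite{LNW}, and the work of Eskin, Filip and Wright removes the assumption on the rank \cite{EFW}. Both proofs derive a contradiction from an infinite family. They do not say how many closed orbits there can be, or how large.

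Here we bound the total size of the closed orbits by the size of the orbit closure that contains them. Below $\chi$ is the Euler characteristic and $\vol$ is the log canonical volume, both taken modulo scaling of the 1-form. Sums over $\cC\subset\cM$ run over all closed orbits in $\cM$.

\begin{thm}\label{T:main}
If $\cM$ is a non-arithmetic rank 1 orbit closure of complex dimension $n$, then
$$\sum_{\cC\subset\cM}|\chi(\cC)|\le n^{20n}\vol(\cM).$$
In particular, $\cM$ contains at most $n^{20n}\vol(\cM)$ closed orbits.
\end{thm}

The constant does not involve the genus, the field of definition or the discriminant. In dimension three, which includes the eigenform loci of genus 2, there is a purely topological bound with a small constant.

\begin{thm}\label{T:three}
If $\cM$ is a non-arithmetic orbit closure of complex dimension three, then
$$\sum_{\cC\subset\cM}|\chi(\cC)|\le 16\vol(\cM)\le 48\,\chi(\cM).$$
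\end{thm}

\begin{cor}
A three dimensional orbit closure $\cM$ is arithmetic if and only if $\sum_{\cC\subset\cM}|\chi(\cC)|>48\,\chi(\cM)$.
\end{cor}

The corollary holds because an arithmetic $\cM$ of dimension three contains infinitely many closed orbits of square-tiled surfaces.

Theorem \ref{T:three} is optimal up to the value of the constant. Let $\cC_0$ be the orbit of the double regular $(2g+1)$-gon, $g\ge 2$, and form $\cM$ by marking one arbitrary regular point. Then $\chi(\cM)=(2g-1)|\chi(\cC_0)|$, and the regular Weierstrass points give closed orbits that contribute $(2g+1)|\chi(\cC_0)|$ to the sum. So linear growth occurs, and $48$ cannot be replaced by a number below $5/3$. We do not determine the best constant in either theorem.

\subsection{Terminology}
We use the conventions of \cite{LNW}. Surfaces carry a level three structure, zeros are labelled, and marked points count as zeros of order 0. An orbit closure $\cM$ is an affine invariant submanifold \cite{EM,EMM}, and we identify it with the connected manifold that is properly immersed onto it. It is \emph{non-arithmetic} if its field of definition $\bk(\cM)$ is not $\bQ$.

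By Filip's theorem \cite{Fi1}, $S=\cM/\bC^*$ is a smooth quasi-projective variety of dimension $n-1$. Let $\oS$ be a smooth projective compactification whose boundary $\partial$ has simple normal crossings, and put $K=K_{\oS}+\partial$.

\begin{defn}
The \emph{volume} of a divisor $D$ on a projective variety of dimension $m$ is $\vol(D)=\limsup_j m!\,h^0(jD)/j^m$. We set $\vol(\cM)=\vol(K)$ and $\chi(\cM)=\chi(S)$.
\end{defn}

The number $\vol(\cM)$ depends only on the variety $S$. For a closed orbit $\cC$, the quotient $\cC/\bC^*$ is a Teichm\"uller curve, and $\vol(\cC)=|\chi(\cC)|\ge1$ is its hyperbolic area divided by $2\pi$. Both $\chi$ and $\vol$ are multiplicative in finite \'etale covers. The displayed inequalities therefore also hold without level structure, if these invariants are taken in the orbifold sense.

\subsection{Outline of proof}
Let $L$ be the line bundle on $S$ spanned by the 1-form $\omega$. We will choose $\oS$ so that $L$ extends to a subbundle of the Hodge bundle. Theorem \ref{T:main} comes from the following result, in which the rank is arbitrary.

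\begin{thm}\label{T:general}
If $\cM$ is a non-arithmetic orbit closure of dimension $n$ and rank $\rho$, then
$$\sum_{\cC\subset\cM}|\chi(\cC)|\le n^{20\rho n}\vol(K-L).$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:main} from Theorem \ref{T:general}]
In rank 1, $L$ is a direct summand of the Hodge bundle (Section \ref{S:compact}). Hence it is nef, and $\vol(K-L)\le\vol(K)$.
\end{proof}

Theorem \ref{T:general} is proved in Section \ref{S:proof}. A closed orbit is a straight line in projectivized period coordinates, and along this line a Galois conjugate of the tangent space of $\cM$ has an extra endomorphism preserving the Hodge filtration. The lines with such endomorphisms solve an algebraic differential equation. Many derivatives of this equation may be needed to cut out its solution set. We show that a number of derivatives depending only on $n$ nevertheless detects each component, as a distinguished subvariety in the sense of intersection theory. This gives a degree bound that is linear in the volume. A monodromy argument then recovers the closed orbits from these components.

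Theorem \ref{T:three} is proved in Section \ref{S:three}, where the differential equation reduces to a single Wronskian.

\subsection{Context}
We discuss the closest earlier results and the sources of the method.

\head{Finiteness theorems.}
McMullen proved finiteness in each non-arithmetic eigenform locus of genus 2, and then classified the closed orbits in $\mathcal H(1,1)$ that are not arithmetic \cite{McD,McT}. For effective results in genus 3, see \cite{BHM,LM}. Baldi and Urbanik reproved the finiteness theorem of \cite{EFW} by differential algebra and gave an algorithm that computes the maximal atypical orbit closures \cite{BU}. Yang recently proved that each principal stratum has finitely many non-arithmetic closed orbits \cite{Y}. As far as we know, no bound by the volume with a constant depending only on the dimension has appeared. The second theorem of \cite{LNW}, on completely parabolic surfaces, has been extended to all ranks by Gottlieb Fenves \cite{GF}, and we do not return to it.

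\head{Marked points on Veech surfaces.}
If $\cM$ is obtained by marking one point on a non-arithmetic Veech surface, its closed orbits come from periodic points. These are finite in number by Gutkin--Hubert--Schmidt \cite{GHS} and M\"oller \cite{M2}, and M\"oller deduced a bound in terms of the genus from work of Buium. In this case the ratio of $\sum|\chi(\cC)|$ to $\chi(\cM)$ is the number of regular periodic points divided by the absolute Euler characteristic of the surface punctured at its zeros. Theorem \ref{T:three} bounds the same ratio when there is no Veech surface to fiber over.

\head{Methods.}
Detecting torsion by a differential operator goes back to Manin \cite{Ma}. Counting solutions of differential equations by B\'ezout's theorem goes back to Buium and Hrushovski--Pillay \cite{HP}; see also \cite{Bi}. The conjugate planes that we use underlie the Hodge--Teichm\"uller planes of Matheus--Wright \cite{MW}. The independence of Galois conjugate monodromies is a main tool of \cite{LNW} and \cite{EFW}. Our degree estimate adapts one of Fulton--MacPherson and Ein--Lazarsfeld \cite{EL} to a divisor that need not be nef. We do not use any earlier finiteness theorem.

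\section{Background}

For nef bundles, volumes and Zariski decompositions we refer to \cite{Laz}. We write line bundles additively when convenient, and omit pull backs from the notation. For divisor classes, $D\le D'$ means that $D'-D$ is pseudo-effective; this implies $\vol(D)\le\vol(D')$.

\subsection{Conjugates of the tangent space}
Let $p:H^1_{rel}\to H^1$ be the map from relative to absolute real cohomology. The tangent spaces of $\cM$ are the complexified fibers of a local system $T\subset H^1_{rel}$ of dimension $n$ on $S$, and $p(T)$ has dimension $2\rho$. Period coordinates identify $S$ locally with an open subset of $\bP(T_\bC)$. The local system $\ker(p)$ is trivial.

\begin{thm}[Wright \cite{W}, Filip \cite{Fi1,Fi2}; M\"oller \cite{M1,M2} for closed orbits]\label{T:hodge}
The local system $T$ is defined over the totally real number field $\bk(\cM)$, and $\bk(\cM)\subset\bk(\cC)$ for every closed orbit $\cC\subset\cM$. Let $T^\sigma\subset H^1_{rel}$ be its conjugate under an embedding $\sigma:\bk(\cM)\to\bR$.
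\begin{enumerate}
\item The spaces $p(T^\sigma)$ are symplectic and pairwise orthogonal.
\item The holomorphic 1-forms whose relative classes lie in $T^\sigma_\bC$ form a holomorphic bundle $\cF^\sigma$ of rank $\rho$, which defines a variation of Hodge structure on $p(T^\sigma)$.
\end{enumerate}
\end{thm}

We write $\cF$ for $\cF^{\mathrm{id}}$. From now on $\cM$ is non-arithmetic, and $\sigma$ is a fixed embedding other than the identity.

\subsection{Monodromy of a closed orbit}
Let $\cC\subset\cM$ be a closed orbit, and extend $\sigma$ to $\bk(\cC)$. Along $\cC$ there is a flat splitting $H^1_{rel}=V\oplus V'$ defined over $\bk(\cC)$, where $V$ is spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, and $V'=p^{-1}(p(V)^\perp)$. Let $\pi$ be the projection onto $V$, and let $\pi^\sigma$ be the conjugate projection onto $V^\sigma\subset T^\sigma$.

Theorem \ref{T:hodge}(2), applied to $\cC$, shows that $\pi^\sigma$ sends holomorphic 1-forms to holomorphic 1-forms. Thus \emph{$\pi^\sigma$ preserves $\cF^\sigma$ at every point of $\cC$}.

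Let $\Gamma$ be the monodromy group of $H^1_{rel}$ over $\cC$, let $G$ be its Zariski closure, and let $\fg$ be the Lie algebra of $G$. We let $\fsl(V)$ act by zero on $V'$, and likewise for the conjugates.

\begin{lem}\label{L:decouple}
The Lie algebra $\fg$ contains $\fsl(V)$ and $\fsl(V^\sigma)$. The latter acts by zero on $T$.
\end{lem}

\begin{proof}
The Veech group is Zariski dense in $SL(V)$, so $\fg\subset\fsl(V)\oplus\End(V')$ surjects onto $\fsl(V)$. Let $\gamma\in\Gamma$ come from a pseudo-Anosov map with dilatation $\mu$. Its eigenvalues on $V'$ have absolute values strictly between $\mu^{-1}$ and $\mu$ \cite[Theorem 5.3]{McB}. Hence $\mu^2$ is an eigenvalue of $\operatorname{Ad}\gamma$ on $\fg$ but not on $\End(V')$. So $\fg\cap\fsl(V)$ is a non-zero ideal of $\fsl(V)$, and equals $\fsl(V)$. As $\fg$ is defined over $\bQ$, it also contains $\fsl(V^\sigma)$. Finally $T\subset V'^\sigma$, by Theorem \ref{T:hodge}(1).
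\end{proof}

\begin{lem}\label{L:germ}
Let $\cX$ be a germ of analytic set at the origin of a complex algebraic representation of $G$. If $\cX$ is $\Gamma$-invariant, then near the origin it is preserved by the local flows of $\fg$.
\end{lem}

\begin{proof}
Let $I$ be the ideal of $\cX$, and $\mathfrak m$ the maximal ideal of the origin. The image of $I$ in the algebraic representation $\cO/\mathfrak m^j$ is invariant under $\Gamma$, hence under $\fg$. By Krull's theorem $I=\bigcap_j(I+\mathfrak m^j)$, so $\fg$ preserves $I$.
\end{proof}

\subsection{Compactification and positivity}\label{S:compact}
Recording the curve and its $s$ zeros defines a proper immersion $S\to\cM_{g,s}$. Because of the level structure, we can choose $\oS$ to carry a family of stable pointed curves extending the family over $S$ \cite[2.24]{dJ}. The monodromy around each component of $\partial$ is then a non-trivial multitwist, and is unipotent on $H^1_{rel}$.

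Let $\cT$, $\cT^\sigma$ and $p\cT^\sigma$ be Deligne's canonical extensions of $T_\bC$, $T^\sigma_\bC$ and $p(T^\sigma)_\bC$. These are algebraic vector bundles on $\oS$ with logarithmic connections and trivial determinants. Canonical extension commutes with pull back, and single valued flat sections extend holomorphically.

The bundles $\cF$ and $\cF^\sigma$ extend to direct summands of the Hodge bundle, which is nef. So they are nef subbundles of $\cT$ and $\cT^\sigma$, and $\cF^\sigma$ is also a subbundle of $p\cT^\sigma$. After blowing up inside $\partial$, we may assume that $L$ extends to a subbundle of $\cF$. On the completed Teichm\"uller curve of a closed orbit $\cC$ one has \cite{M1}
\begin{equation}\label{E:degL}
\deg L=|\chi(\cC)|/2 .
\end{equation}

Let $\Omega=\Omega^1_{\oS}(\log\partial)$. The connection gives a map $\Omega^*\to\Hom(L,\cT/L)$, which is an isomorphism over $S$ because periods are coordinates. Its determinant vanishes on an effective divisor $R$ supported on $\partial$, and
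\begin{equation}\label{E:R}
K=nL+R .
\end{equation}
Let $\cQ$ be the pull back of the logarithmic cotangent bundle of $\overline{\cM}_{g,s}$, that is, the bundle of quadratic differentials with at most simple poles at the $s$ points. It is nef \cite[Proposition 4.7]{Ko}, and the map $\cQ\to\Omega$ is onto over $S$. Finally, put
$$\lambda=\det\cF+\det\cF^\sigma .$$

\begin{lem}\label{L:nef}
The bundles $\cT$, $\cT^\sigma$, $p\cT^\sigma$ and their duals become nef after tensoring with $\lambda$. The classes $\lambda$ and $\lambda-L$ are nef. Moreover $0\le\lambda\le nK$.
\end{lem}

\begin{proof}
Each of these bundles is an iterated extension of trivial bundles, of $\cF$ or $\cF^\sigma$, and of their duals. Since $\cF^*\otimes\det\cF=\bigwedge^{\rho-1}\cF$ is nef, and likewise for $\cF^\sigma$, the first claim follows. The second follows because $L^{-1}$ is a quotient of $\cT^*$.

For the last claim, restrict to the normalization of an irreducible curve that meets $S$. There $\Omega$ is nef, being generically generated by $\cQ$. So all its subsheaves have slope at most $\deg K$, and $\deg K\ge0$. As $\cF$ is nef, subsheaves of $\cF^*\otimes\Omega$ also have slope at most $\deg K$. The kernel of the Higgs field $\cF\to\cF^*\otimes\Omega$ is a Higgs subsheaf of the Higgs bundle of a polarized variation of Hodge structure, so it has degree at most zero \cite{Si}. Therefore $\deg\cF\le\rho\deg K$, and the same holds for $\cF^\sigma$. Since $2\rho\le n$, the class $nK-\lambda$ has non-negative degree on every curve meeting $S$. It is thus pseudo-effective by \cite{BDPP}.
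\end{proof}

\subsection{Distinguished subvarieties}
Let $I$ be a non-zero ideal sheaf on an irreducible variety. Its \emph{distinguished subvarieties} are the images of the irreducible components of the exceptional divisor of the blow-up of $I$. They include the irreducible components of the zero set of $I$. If $I=0$, we call the whole variety its only distinguished subvariety.

\begin{lem}\label{L:degree}
Let $Y$ be an irreducible projective variety, $B$ a nef divisor, and $R_0$ an effective Cartier divisor disjoint from a dense open set $Y^\circ$. Let $\cE\to\cO(R_0)$ be a map from a vector bundle such that $\cE\otimes B$ is nef, and let $I$ be its image over $Y^\circ$. Then
$$\sum_Z B^{\dim Z}\cdot\overline Z\le\vol(2B+R_0),$$
where $Z$ runs over the distinguished subvarieties of $I$.
\end{lem}

\begin{proof}
We may assume $I\ne0$. Let $N=\dim Y$, and let $J\subset\cO(R_0)$ be the image of $\cE$. Pass to a resolution of $Y$ on which the fractional ideals $J$ and $J+\cO$ generate invertible sheaves $\cO(D)$ and $\cO(D')$. The divisors $D'-D$ and $R_0-D'$ are effective. The line bundles $B+D$ and $B+D'$ are nef, being quotients of $\cE\otimes B$ and $(\cE\oplus\cO)\otimes B$. With $H=2B+D$ and $H'=2B+D'$ we get
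$$\vol(2B+R_0)\ge H'^N-H^N=(D'-D)\cdot\sum_{i=0}^{N-1}H'^{\,i}H^{N-1-i}.$$
If $Z$ is distinguished of dimension $i$, some component $F$ of $D'-D$ maps generically finitely to a component of the exceptional divisor lying over $Z$. Then $D$ has positive integer degree on the general fiber of $F\to\overline Z$, so
$$F\cdot H'^{\,i}H^{N-1-i}\ge F\cdot B^i(B+D)^{N-1-i}\ge B^i\cdot\overline Z .$$
All other terms are non-negative.
\end{proof}

\begin{lem}\label{L:jets}
Let $\xi$ be a vector field and $f_1,\ldots,f_b$ regular functions on an irreducible complex affine variety of dimension $N$. Let $I_k$ be the ideal generated by the $\xi^if_a$ with $i\le k$, and let $I_\infty=\bigcup_kI_k$. Then every irreducible component $Z$ of the zero set of $I_\infty$ is a distinguished subvariety of $I_N$.
\end{lem}

\begin{proof}
We may assume $I_\infty\neq0$. Choose a component of the exceptional divisor of the normalized blow-up of $I_\infty$ that maps onto $Z$. Let $v$ be its valuation, $\cO_v$ the valuation ring, and $F$ the residue field.

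Pick $f\in I_\infty$ with $v(f)$ minimal. The ring $\cO[I_\infty/f]$ is stable under $\xi$, because
\begin{equation}\label{E:quot}
\xi(h/f)=\xi h/f-(h/f)(\xi f/f).
\end{equation}
In characteristic zero, a derivation of a Noetherian domain preserves its integral closure \cite{Se}. So $\xi$ preserves $\cO_v$. Since $\xi f/f\in\cO_v$ and $v(f)>0$, a uniformizer $t$ satisfies $\xi t/t\in\cO_v$. Hence $v(\xi h)\ge v(h)$ for all $h$. It follows that $\xi$ induces a derivation of $F$ preserving $\bC(Z)$, and that we may take $f$ among the $f_a$.

Let $F_k\subset F$ be generated over $\bC(Z)$ by the residues of the $\xi^if_a/f$ with $i\le k$. Normalization is finite, so $\bigcup_kF_k$ has transcendence degree $N-1$ over $\bC$. By \eqref{E:quot}, $\xi F_k\subset F_{k+1}$. If $F_{k+1}$ is algebraic over $F_k$, then the algebraic closure of $F_k$ in $F$ is $\xi$-stable and contains $F_1$, so by \eqref{E:quot} it contains every $F_j$. The transcendence degree of $F_k$ therefore increases strictly until it reaches $N-1$.

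In particular $F_N$ has transcendence degree $N-1$. But $F_N$ is the function field of the center of $v$ on the blow-up of $I_N$. This center is thus a component of the exceptional divisor, and it maps onto $Z$.
\end{proof}

\section{Proof of Theorem \ref{T:general}}\label{S:proof}

If $n=2$, then $\cM$ is a closed orbit and the theorem follows from \eqref{E:degL}. We assume $n\ge3$. Put $\cG=\Hom(p\cT^\sigma,\cO^\rho)$ and
$$Y=\bP(\cT)\times_{\oS}\bP(\cG),\qquad N=\dim Y=2n+2\rho^2-3,$$
where $\bP$ denotes the bundle of lines. Write points of $Y$ as $y=(x,[u],[\alpha])$, and let $U$ and $A$ be the classes $\cO(1)$ of the two factors. The equation $\det(\alpha|_{\cF^\sigma})=0$ defines a divisor $\Delta$ of class $\rho A-\det\cF^\sigma$.

Let $Y^\circ$ be the set where $x\in S$, $u\notin L_x$ and $y\notin\Delta$. It is foliated by curves: $x$ moves along the line $\bP(\bC\omega+\bC u)$ in period coordinates, while $u$ and $\alpha$ are parallel. The only role of $\alpha$ is to provide a complement to $\cF^\sigma$.

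By Lemma \ref{L:nef}, the class
$$B=(U+\lambda)+(A+\lambda)+(\lambda-L)+\lambda$$
is a sum of four nef classes. For an irreducible $Z\subset Y^\circ$, put $\deg Z=B^{\dim Z}\cdot\overline Z$.

For a closed orbit $\cC$, let $Z_\cC\subset Y^\circ$ be the set where $x\in\cC/\bC^*$ and $u\in V_\bC$. It is dense in a $\bP^1\times\bP^{2\rho^2-1}$ bundle over the Teichm\"uller curve. The term $\lambda(U+\lambda)(A+\lambda)^{2\rho^2-1}$ occurs at least twice in $B^{\dim Z_\cC}$, and its value is the degree of $\lambda$ on that curve. Since $\lambda-L$ is nef, \eqref{E:degL} gives
\begin{equation}\label{E:lower}
|\chi(\cC)|\le\deg Z_\cC .
\end{equation}

For $y\in Y^\circ$, let $\cA_y\subset\End(\cT^\sigma_x)$ be the algebra of endomorphisms whose flat extension preserves $\cF^\sigma$ along the leaf through $y$. For $0\le c<n^2$, put
$$Y_c=\{y\in Y^\circ:\codim\cA_y\le c\}.$$

\begin{lem}\label{L:Yc}
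The set $Y_c$ is Zariski closed in $Y^\circ$. The degrees of its irreducible components add up to at most $n^{5N}\vol(2B+R)$.
\end{lem}

\begin{proof}
Step 1: Poles. Consider the $(\bC^*)^2$ bundle over $Y$ on which non-zero vectors $\omega\in L_x$ and $u\in[u]$ are chosen. Let $\xi$ be the rational vector field on it that moves $\omega$ with velocity $u$ and keeps $u$ and $[\alpha]$ parallel. By Cramer's rule, the product of $\xi$ with a local equation of $R$ is regular and tangent to the boundary. So $\nabla=\nabla_\xi$ increases poles along $R$ and $\Delta$ by at most $R+\Delta$. It is homogeneous of degree $-1$ in $\omega$ and $1$ in $u$.

Let $\Phi\in\End(\cT^\sigma)$ be the projection onto $\cF^\sigma$ along $\ker(\alpha\circ p)$. It has poles at most $\Delta$. Put $\Psi(e)=(1-\Phi)e\Phi$, so that $e$ preserves $\cF^\sigma$ exactly when $\Psi(e)=0$. Then $\nabla^i\Psi$ is a regular section on $Y$ of
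$$\End(\End\cT^\sigma)\otimes\cO\bigl(i(L+U+R)+(i+2)\Delta\bigr).$$

Step 2: Equations. Let $q=n^2$. Near a general point of a given leaf, the kernels $E_i$ of $(\Psi,\nabla\Psi,\ldots,\nabla^{i-1}\Psi)$ form a decreasing chain of subbundles of $\End\cT^\sigma$ containing $\cA$. We have $E_i=E_{i+1}$ for some $i\le q$. Differentiating the equations of $E_i$ then shows that $E_i$ is flat along the leaf, so $E_i=E_q=\cA$.

Thus $y\in Y_c$ if and only if the minors of size $c+1$ of $(\Psi,\ldots,\nabla^{q-1}\Psi)$ vanish along the leaf through $y$. In the notation of Lemma \ref{L:jets}, applied in affine charts to these minors and a generator of the foliation, $Y_c$ is the zero set of $I_\infty$. The ideals $I_k$ do not depend on the generator or on trivializations. So $Y_c$ is closed, and its components are distinguished subvarieties of $I_N$.

Step 3: Degrees. Group the minors according to the orders of the derivatives that occur, and differentiate at most $N$ times. By Step 1, $I_N$ is generated by the entries of sections of bundles
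$$\cW\otimes\cO\bigl(i(L+U+R)+j\Delta\bigr),\qquad i\le j\le q^2+q+N\le 2n^4,$$
where $\cW$ is a tensor product of at most $4q$ copies of $\cT^\sigma$ and its dual. Put $t=n^5$, so that $t\ge\max(4q,i,j\rho)$. Each section gives a map to $\cO(tR)$ from $\cE=\cW^*\otimes\cO(-i(L+U)-j\Delta)$. The bundle $\cE\otimes tB$ is the product of the nef bundle $\cW^*\otimes t\lambda$ with the nef class
$$(t-i)(U+\lambda)+(t+i)(\lambda-L)+(t-j\rho)(A+\lambda)+j\rho\lambda+j\det\cF^\sigma .$$
Now apply Lemma \ref{L:degree} to $tB$, $tR$ and the direct sum of these bundles $\cE$.
\end{proof}

The codimension of $\cA_y$ is constant on $Z_\cC$. Call it $c(\cC)$. The next lemma is where non-arithmeticity does its work.

\begin{lem}\label{L:local}
Let $y_0\in Z_\cC$ and $c=c(\cC)$. The flat extension of $\pi^\sigma$ preserves $\cF^\sigma$ at every point of $Y_c$ near $y_0$.
\end{lem}

\begin{proof}
Trivialize the local systems near the image $x_0\in S$ of $y_0$. The lines near $\bP(V_\bC)$ are the graphs of small elements $a\in\Hom(V,T\cap V')_\bC$. Write $\cA_a$ for the algebra attached to the line $a$ near $x_0$. It is cut out by linear equations holomorphic in $a$. So $\cZ=\{a:\codim\cA_a\le c\}$ is an analytic germ, on which $\cA_a$ has constant dimension and varies continuously. We must show that $\pi^\sigma\in\cA_a$ for small $a\in\cZ$.

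Given a loop in the Teichm\"uller curve, all sufficiently close lines can be continued along it, and the property of preserving $\cF^\sigma$ persists by analytic continuation. Hence the germ
$$\cX=\{(a,e):a\in\cZ,\ e\in\cA_a\}$$
at $(0,0)$ is invariant under the linear action of $\Gamma$. By Lemmas \ref{L:decouple} and \ref{L:germ}, it is preserved by $\fsl(V^\sigma)$, which does not move $a$. So $[\fsl(V^\sigma),\cA_a]\subset\cA_a$ for all small $a\in\cZ$.

Since $\pi^\sigma\in\cA_0$, there are $e_a\in\cA_a$ tending to $\pi^\sigma$ as $a\to0$. After projecting to the $\fsl(V^\sigma)$ invariants, we may assume that $e_a$ commutes with $\fsl(V^\sigma)$. Then $e_a$ is a scalar close to 1 on $V^\sigma$, and a small endomorphism on $T^\sigma\cap V'^\sigma$. So $\pi^\sigma$ is a polynomial in $e_a$, and lies in the algebra $\cA_a$.
\end{proof}

Now fix $c$ and an irreducible component $Z$ of $Y_c$. Let $\cS$ be the set of closed orbits with $c(\cC)=c$ and $Z_\cC\subset Z$, and let $Z^\nu$ be the normalization of $Z$. For each $\cC\in\cS$, choose an irreducible subvariety $Z^\nu_\cC\subset Z^\nu$ mapping onto $Z_\cC$, and a point $y_\cC$ on it. Transport the projection $\pi|_T$ of $\cC$ along all paths in $Z^\nu$ from $y_\cC$ to a fixed base point. As $\cC$ varies in $\cS$, we obtain a monodromy invariant set $\cP\subset\End(T)$ of idempotents of rank two.

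\begin{lem}\label{L:finite}
The set $\cP$ has at most $n/2$ elements.
\end{lem}

\begin{proof}
Fix $\cC\in\cS$. Let $\fg_Z$ be the Lie algebra of the Zariski closure of the monodromy of $H^1_{rel}$ over $Z^\nu$, based at $y_\cC$. The variety $Z_\cC^\nu$ dominates the Teichm\"uller curve, so the image of its fundamental group in that of the curve has finite index. Hence $\fg_Z\supset\fg$.

An endomorphism commuting with $\fsl(V)$ is scalar on $V$ and preserves $V'$. So an idempotent of rank two that commutes with $\fsl(V)$ is either equal to $\pi$ or \emph{orthogonal} to it, meaning that both products vanish. The same is true for $\pi^\sigma$.

Let $\mathfrak E$ be the space of real endomorphisms of $T^\sigma$ that kill $T^\sigma\cap\ker(p)$ and whose flat extensions preserve $\cF^\sigma$ on the universal cover of $Z^\nu$. It is monodromy invariant. This cover is normal and connected, so $\pi^\sigma\in\mathfrak E$ by Lemma \ref{L:local} and the identity theorem.

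If $e\in\mathfrak E$ induces zero on $p(T^\sigma)$, it maps $\cF^\sigma$ to $\cF^\sigma\cap\ker(p)=0$. Being real, it also kills $\overline{\cF^\sigma}$, so $e=0$. Thus $\mathfrak E$ embeds in the endomorphisms of the polarized Hodge structure $p(T^\sigma)$. On these the form $\operatorname{tr}(ee^\dagger)$ is positive definite, where $\dagger$ is the symplectic adjoint. This form is monodromy invariant, so $\fg_Z$ acts on $\mathfrak E$ through a compact Lie algebra. Therefore $\fsl(V^\sigma)\simeq\fsl(2,\bR)$ acts trivially on $\mathfrak E$.

It follows that distinct monodromy translates of $\pi^\sigma|_{T^\sigma}$ are orthogonal, so there are finitely many. By Galois conjugation, $\pi|_T$ has a finite monodromy orbit too. This applies to every orbit in $\cS$. Hence each element of $\cP$, transported to $y_\cC$ along any path, commutes with $\fg_Z\supset\fsl(V)$, and so is equal or orthogonal to $\pi|_T$. As $\cC$ was arbitrary, the elements of $\cP$ are pairwise orthogonal.
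\end{proof}

\begin{cor}\label{C:component}
$\sum_{\cC\in\cS}\deg Z_\cC\le 2^Nn\deg Z$.
\end{cor}

\begin{proof}
The set $\cP$ defines an \'etale cover $Z^\sharp\to Z^\nu$ of degree at most $n/2$, carrying a tautological flat section $\pi$ of $\End(T)$. Compactify $Z^\sharp$ by normalizing $\overline Z$ in it. The section $\pi$ extends to an endomorphism of $\cT$ on a resolution of this compactification, and hence on the compactification itself.

Consider the map $(1-\pi):L\oplus\cO(-U)\to\cT$. Near the point of $Z^\sharp$ given by $y_\cC$ and the projection of $\cC$, it vanishes exactly where $\omega$ and $u$ lie in the flat plane $V_\bC$. These are local equations for $Z_\cC$. So for each $\cC\in\cS$, some irreducible component of the zero set has image $Z_\cC$.

The bundle $(L\oplus\cO(-U))\otimes\cT^*\otimes B$ is nef. The claim follows from Lemma \ref{L:degree} with $R_0=0$, applied to each component of the compactification.
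\end{proof}

\begin{lem}\label{L:volume}
$\vol_Y(2B+R)\le 6^N(21n)^{n-1}\vol_{\oS}(K-L)$.
\end{lem}

\begin{proof}
Write $2B+R=2U+2A+D$ with $D=8\lambda-2L+R$. Sections of $j(2B+R)$ are sections over $\oS$ of $\cV_j\otimes\cO(jD)$, where $\cV_j=\Sym^{2j}\cT^*\otimes\Sym^{2j}\cG^*$.

Let $H$ be an ample $\bQ$-divisor on $\oS$. By Lemma \ref{L:nef}, $\cV_j^*\otimes\cO(4j(\lambda+H))$ is globally generated for large divisible $j$. General sections then embed $\cV_j$ in a sum of $\operatorname{rank}\cV_j$ copies of $\cO(4j(\lambda+H))$. Letting $j\to\infty$ and then $H\to0$, we obtain
$$\vol_Y(2B+R)\le\frac{2^N\,N!}{(n-1)!\,(n-1)!\,(2\rho^2-1)!}\vol_{\oS}(D+4\lambda)\le 6^N\vol_{\oS}(D+4\lambda).$$
By \eqref{E:R}, $n(K-L)=(n-1)K+R$, so $0\le K\le\frac32(K-L)$. Using $\lambda\le nK$,
$$D+4\lambda=12\lambda-(n+1)K+(n+2)(K-L)\le 21n(K-L).\qedhere$$
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{T:general}]
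Each $Z_\cC$ lies in an irreducible component of $Y_{c(\cC)}$, and $c(\cC)$ takes at most $n^2$ values. Combining \eqref{E:lower}, Corollary \ref{C:component}, and Lemmas \ref{L:Yc} and \ref{L:volume} gives
$$\sum_{\cC\subset\cM}|\chi(\cC)|\le n^3\,(12n^5)^N\,(21n)^{n-1}\vol(K-L).$$
Since $n\ge3$, the constant is at most $n^{8N+4n-1}=n^{20n+16\rho^2-25}$. Since $2\rho\le n$, this is at most $n^{20\rho n}$.
\end{proof}

\section{Proof of Theorem \ref{T:three}}\label{S:three}

Let $n=3$. Then $\cM$ has rank 1, $\oS$ is a surface, and $L=\cF$ and $L_\sigma=\cF^\sigma$ are nef line bundles. The rational Chern classes of $\cT$ vanish because its connection has nilpotent residues. As $\cT$ has graded pieces $\cO$, $L$ and $L^{-1}$, this gives $L^2=0$, and so $R\cdot L=K\cdot L$.

Let $P\to\oS$ be the $\bP^1$ bundle of planes $\Pi\subset\cT_x$ containing $L_x$, and let $h$ be the class of $\Hom(\Pi/L,L)$. It is a quotient of $\Hom(\cT/L,L)$, whose graded pieces are $L$ and $L^{\otimes2}$. Hence $h$ is nef, and $h^2\cdot L=3L^2=0$.

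The lines in period coordinates lift to a foliation of $P$. By Cramer's rule it is given by a regular map $\cO(-h-R)\to T_P$. If $\xi$ is the image of a local generator, and $\eta$ is a local generator of $L_\sigma$, the Wronskian
$$W=\eta\wedge\nabla_\xi\eta\wedge\nabla_\xi^2\eta\in\det\cT^\sigma$$
defines a section of $3h+3R-3L_\sigma$. It vanishes along a leaf exactly when $L_\sigma$ stays in a flat plane along that leaf. In particular it vanishes on the leaf $\widetilde\cC$ given by a closed orbit $\cC$, where $L_\sigma$ spans $V^\sigma_\bC$.

\begin{lem}\label{L:rigid}
No irreducible subvariety of $P$ of dimension at least two that is invariant under the foliation, and on which $W$ vanishes, contains $\widetilde\cC$.
\end{lem}

\begin{proof}
Suppose otherwise, and parameterize the nearby lines by $a\in\Hom(V,T\cap V')_\bC\simeq\bC^2$ as in Lemma \ref{L:local}. The lines along which $W$ vanishes form a $\Gamma$-invariant germ of positive dimension. By Lemma \ref{L:germ} it is preserved by $\fsl(V)$, whose non-zero orbits are open. So it contains all small $a$.

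Thus $L_\sigma$ spans a flat plane along each line $a$. As in Lemma \ref{L:local}, this plane is invariant under $\fsl(V^\sigma)$, so it equals $V^\sigma_\bC$. By analytic continuation, $L_\sigma$ spans $V^\sigma_\bC$ on the universal cover of $S$. Hence $V^\sigma$, and therefore $V$, is invariant under the monodromy of $S$.

The projection of $\omega$ to the trivial local system $T/V$ is now a non-zero section of $L^{-1}$ on $\oS$. This is impossible, since $L$ is nef and, by \eqref{E:degL}, not numerically trivial.
\end{proof}

\begin{lem}\label{L:BMY}
$3K\cdot L\le\vol(K)\le3\chi(S)$.
\end{lem}

\begin{proof}
Blowing up in $\partial$ changes none of these numbers. So we may assume that the image of $\bigwedge^2\cQ\to\cO(K)$ is $\cO(K-F)$, with $F$ effective and supported on $\partial$. Then $K-F$ is nef.

A component $D$ of $\partial$ with $L\cdot D>0$ maps non-constantly to the boundary of $\overline{\cM}_{g,s}$. At a general point of $D$, the bundle $\Omega$ is then generated by two forms pulled back from $\overline{\cM}_{g,s}$: the logarithmic differential of a boundary equation, and the differential of a function that is not constant on $D$. Hence $F\cdot L=0$.

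Let $K=K^++K^-$ be the Zariski decomposition. Since $K-F$ is nef, $F-K^-$ is effective, and so $K^-\cdot L=0$. By \eqref{E:R},
$$\vol(K)=K^+\cdot K\ge3K^+\cdot L=3K\cdot L .$$

The log minimal model of $(\oS,\partial)$ contracts only components of $K^-$, which lie in $\partial$. None of them is contracted to a point off the remaining boundary. Indeed, such a point would have finite local fundamental group, whereas a non-trivial multitwist has infinite order. So the complement of the boundary in the minimal model is $S$. The logarithmic Bogomolov--Miyaoka--Yau inequality for log canonical pairs \cite[Theorem 0.1]{La} now gives $(K^+)^2\le3\chi(S)$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{T:three}]
By Lemma \ref{L:BMY} it suffices to show that $\sum|\chi(\cC)|\le48K\cdot L$. We may assume that $\cM$ contains a closed orbit, so $W\not\equiv0$ by Lemma \ref{L:rigid}.

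Write the class of an irreducible component $D$ of $\{W=0\}$ as $a_Dh+M_D$, with $M_D$ pulled back from $\oS$. Put $b_D=M_D\cdot L=D\cdot h\cdot L$. The numbers $a_D$ and $b_D$ are non-negative, and
$$\sum_Da_D\le3,\qquad\sum_Db_D\le(3R-3L_\sigma)\cdot L\le3K\cdot L .$$

If $D$ contains some $\widetilde\cC$, then $D$ is not invariant, by Lemma \ref{L:rigid}. Differentiating its equation along $\xi$ gives a non-zero section of $(D+h+R)|_D$, which vanishes on every leaf contained in $D$. Intersect its divisor with the nef class $L$ and use \eqref{E:degL}:
$$\frac12\sum_{\widetilde\cC\subset D}|\chi(\cC)|\le(D+h+R)\cdot D\cdot L=(2a_D+1)b_D+a_D\,K\cdot L .$$
The sum of the right side over all $D$ is at most $(7\cdot3+3)K\cdot L=24K\cdot L$, as required.
\end{proof}

\end{document}
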